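\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Online matching with stochastically reusable resources]{Beating Greedy in Online Matching with Stochastically Reusable Resources via Discontinuous Volterra Equations}
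\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper studies online bipartite matching with adversarial requests and reusable resources, whose units return after random usage durations. For general durations and capacities, the best known competitive ratio is the ratio $1/2$ of the greedy algorithm. We prove that $1/2$ is not optimal. For all usage distributions and all capacities, Ranking is $0.501$-competitive, and a perturbed greedy algorithm is $0.5001$-competitive when rewards depend on the resource. For durations with decreasing failure rate we obtain the optimal ratio $1-1/e$. We then turn to large capacities, and show that the rank-based allocation rule of Goyal, Iyengar and Udwani attains $1-1/e$ asymptotically, uniformly over all usage distributions. This was previously known only in special cases. None of these algorithms uses the usage distributions, and every guarantee holds against the fluid linear program. The proofs treat each resource as a time-varying loss system and rest on a comparison principle for its discontinuous Volterra equation.
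\end{abstract}

\maketitle

\section{Introduction}

Cloud providers, rental firms and labor platforms assign resources that come back after use. Each request must be matched or turned away on arrival, future demand is hard to predict, and the length of a usage is learned only when it ends. The standard worst-case model of this situation is online bipartite matching with reusable resources. An adversary fixes the requests, each match occupies one unit for a random time whose law depends on the resource, and the algorithm is compared with a clairvoyant policy that knows all requests in advance.

When units never return, the problem is well understood. Greedy matching has competitive ratio $1/2$, and Ranking attains the optimal ratio $1-1/e$ \cite{KVV}. The same ratio is optimal with resource-dependent rewards \cite{AGKM,DJK} and with large capacities \cite{KP,MSVV}. For reusable resources, Gong et al.\ \cite{Gong} proved that greedy matching remains $1/2$-competitive. Improvements have required further assumptions. With large capacities, the ratio $1-1/e$ was obtained for deterministic durations in \cite{FNS}, and for arbitrary \emph{known} distributions by Goyal, Iyengar and Udwani \cite{GIU}. The latter work also introduces rank-based allocation, which does not use the distributions, and proves its optimality in special cases. With unit capacities and a \emph{deterministic} duration, Delong et al.\ \cite{Delong} reached $0.589$ by redrawing ranks periodically, and $0.505$ by correlated selection. Durations in $\{0,\infty\}$ amount to matching with stochastic rewards, where $1-1/e$ was obtained in \cite{GU}.

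These works leave two questions which, to our knowledge, have remained open. Does any algorithm beat $1/2$ for general stochastic durations when capacities are small? And can $1-1/e$ be reached for large capacities without knowing the distributions? We answer both affirmatively.

\subsection{Overview of Approach and Key Insights.}
A unit that accepts a request whenever it is free is a loss system with time-varying input. Wang and Chakraborty \cite{WC} describe the fluid limit of such systems by the discontinuous Volterra equation
\begin{equation}\label{eq:WC}
\rho_t=\int_0^t \1_{\{\rho_{u-}<1\}}\bar G(t-u)\lambda(u)\,du,
\end{equation}
with the indicator relaxed to an acceptance function. They prove uniqueness by integrating by parts and applying a sign argument to the difference of cumulative admissions. A one-sided form of that argument is our basic tool. It shows that admissions which saturate the capacity on a set of times outnumber \emph{every} feasible schedule on that set.

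Under a fixed priority order, the requests offered to a unit do not depend on its own durations. Its acceptance probabilities therefore satisfy a discrete form of \eqref{eq:WC} exactly. Comparing them with an optimal fluid schedule gives the ratio $1/2$. The classical analysis of Ranking gains more because adding a resource never hurts a request, and this property fails under reuse. We replace it by a second comparison, in which the feasible schedule is \emph{the algorithm's own mean schedule}. A request that is hurt by the presence of one resource would otherwise have been served by another. It therefore carries mass in the mean schedule of that second resource, and raises its throughput when it is near the bottom of the order.

For large capacities we apply the comparison pathwise to blocks of consecutive units. Their occupancy is controlled by a martingale with frozen terminal time, a device also used in \cite{WC}.

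\subsection{Contributions.}
Let $\ALG$ be the expected reward of the algorithm in question. Let $\LP$ be the value of the fluid program \eqref{eq:LP}, which bounds the clairvoyant reward from above.

\smallskip\noindent
\emph{(i) Arbitrary capacities.} For all usage distributions, a perturbed greedy algorithm satisfies $\ALG\ge0.5001\,\LP$. With equal rewards it is the Ranking algorithm, and $\ALG\ge 0.501\,\LP$ (Theorem~\ref{thm:main}). For distributions with decreasing failure rate, the classical perturbation gives the optimal bound $\ALG\ge(1-1/e)\LP$ (Theorem~\ref{thm:dfr}).

\smallskip\noindent
\emph{(ii) Large capacities.} If every resource has at least $c\ge3$ units, then for all usage distributions rank-based allocation satisfies (Theorem~\ref{thm:rba})
\[
\ALG\ge\Big(1-\frac1e-6\Big(\frac{\log c}{c}\Big)^{1/3}\Big)\LP .
\]

\subsection{Paper Organization.}
Section~\ref{sec:prelim} introduces the model and proves the comparison principle. Section~\ref{sec:unit} treats arbitrary capacities and Section~\ref{sec:large} treats large ones. Section~\ref{sec:oper} discusses information requirements and time-varying durations, and Section~\ref{sec:concl} records what remains open.

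\section{Preliminaries and Notations}\label{sec:prelim}

\subsection{Model and Benchmark.}
\begin{assumption}\label{asm}
An instance consists of
\begin{enumerate}[label=\roman*.]
\item a finite set $I$ of resources, where resource $i$ has $c_i$ units, all initially free, a reward $r_i>0$ per match, and a usage distribution $G_i$ on $[0,\infty]$;
\item requests $t=1,\dots,T$ with arrival times $a_1\le\dots\le a_T$ and compatible sets $N_t\subseteq I$, fixed in advance and revealed one at a time;
\item independent durations $S_{i,t}\sim G_i$. Request $t$ may be matched to one free unit of a resource in $N_t$. A unit of $i$ matched to request $s$ is unavailable to request $t>s$ as long as $S_{i,s}>a_t-a_s$.
\end{enumerate}
\end{assumption}

A \emph{policy} decides on request $t$ from the instance data, independent randomness and the durations $S_{j,s}$ with $s<t$. The clairvoyant value $\OPT$ is the largest expected reward of a policy. An online algorithm is a policy that sees neither future requests nor future returns.

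Write $\bar G_i(a)=\PP(S_{i,t}>a)$, and define the Volterra operator
\[
(K_ix)_t=\sum_{s\le t}K_i(s,t)x_s,\qquad K_i(s,t)=\bar G_i(a_t-a_s)\ \text{ for }s<t,\qquad K_i(t,t)=1 .
\]
Observe that $K_i(s,t)$ is nondecreasing in $s$.

\begin{definition}
A vector $x\in[0,\infty)^T$ is \emph{feasible for $i$} if $(K_ix)_t\le c_i$ for all $t$, and $x_t=0$ whenever $i\notin N_t$.
\end{definition}

The usual fluid program (see \cite{DSSX,FNS,GIU}) is
\begin{equation}\label{eq:LP}
\LP=\max\Big\{\sum_{i,t}r_ix_{it}\;:\;(x_{it})_t\text{ is feasible for every }i,\ \ \sum_ix_{it}\le1\text{ for every }t\Big\}.
\end{equation}
We fix a maximizer $x^*$ throughout.

\begin{lemma}\label{lem:feasible}
Let $z_{it}$ be the probability that a given policy matches $t$ to $i$, and let $z_i=(z_{it})_t$. Then $(K_iz_i)_t$ is the expected number of units of $i$ in use just after the decision on $t$. In particular $z_i$ is feasible for $i$, and $\OPT\le\LP$.
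\end{lemma}
\begin{proof}
The decision on $s$ is independent of $S_{i,s}$. Hence request $s\le t$ holds a unit of $i$ at that moment with probability $z_{is}K_i(s,t)$. Now sum over $s$.
\end{proof}

\subsection{Comparison for Discontinuous Volterra Equations.}
The following lemma is a discrete, one-sided version of the uniqueness argument in \cite[Section 3]{WC}. A related minimality property of the cumulative loss appears in \cite{WC2}.

\begin{lemma}\label{lem:comp}
Let $x,w\in[0,\infty)^T$ satisfy $(K_ix)_t\le(K_iw)_t$ at every $t$ with $x_t>0$. Then $\sum_tx_t\le\sum_tw_t$.
\end{lemma}
\begin{proof}
Put $D_t=\sum_{s\le t}(x_s-w_s)$. Summation by parts gives
\[
(K_ix)_t-(K_iw)_t=D_t-\sum_{s<t}\big(K_i(s+1,t)-K_i(s,t)\big)D_s .
\]
Suppose that $t$ is the first index with $D_t>0$. Then $x_t>w_t\ge0$, so the left side is at most $0$. The right side is at least $D_t>0$, a contradiction.
\end{proof}

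\begin{corollary}\label{cor:single}
Let $c_i=1$ and let $O\subseteq\{t:i\in N_t\}$ be deterministic. Suppose that $i$ accepts exactly those requests of $O$ that find it free. Then its expected number of matches is at least $\sum_{t\in O}x_t$, for every $x$ feasible for $i$.
\end{corollary}
\begin{proof}
Let $w_t$ be the probability of accepting $t$. The unit is in use just after each request of $O$, so $K_iw=1$ on $O$ by Lemma~\ref{lem:feasible}. Apply Lemma~\ref{lem:comp} to $x\1_O$ and $w$.
\end{proof}

This single-unit process is also studied in \cite{GIU}, where its expected throughput is shown to be monotone in $O$.

\section{Competitive Ratio for Arbitrary Capacities}\label{sec:unit}

\subsection{Setup.}
Regarding each unit as a separate resource does not decrease $\LP$, since $x^*_{it}$ can be divided equally among the units of $i$. We therefore assume in this section that $c_i=1$ for all $i$.

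\begin{definition}[Perturbed greedy \cite{KVV,AGKM}]\label{def:pg}
Let $h:[0,1]\to[0,1]$ be continuous and nonincreasing. Draw independent uniform ranks $y_j\in[0,1]$ once, and give resource $j$ the priority $\pi_j=r_jh(y_j)$. Say that $j$ \emph{precedes} $k$ if $\pi_j>\pi_k$, or if $\pi_j=\pi_k$ and $y_j<y_k$. Each request is served by its first free compatible resource in this order, if there is one.
\end{definition}

With equal rewards the resources are ordered by rank, whatever $h$ is, and the algorithm is Ranking.

Let $M_j$ be the number of matches of $j$, and let $z_{jt}$ be the probability that $j$ serves $t$. Let $\Pi_t$ be the priority of the resource serving $t$, with $\Pi_t=0$ if $t$ is lost. We say that $t$ \emph{reaches} $j$ if no resource preceding $j$ serves it, and denote this event by $R_{jt}$.

\begin{lemma}\label{lem:delete}
Fix all ranks and durations. Deleting a resource $j$ does not change the requests served by any resource that precedes $j$.
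\end{lemma}
\begin{proof}
Resource $k$ serves $t$ exactly when $k\in N_t$ is free and no member of $N_t$ preceding $k$ is free. If $k$ precedes $j$, this condition involves only resources preceding $j$. The claim follows by induction on $t$.
\end{proof}

\begin{proposition}\label{prop:through}
For every deterministic $x$ feasible for $j$,
\[
\E[M_j\mid y_j]\ge\sum_tx_t\,\PP(R_{jt}\mid y_j).
\]
\end{proposition}
\begin{proof}
Condition on all ranks and on the durations of all resources other than $j$. By Lemma~\ref{lem:delete} this fixes the set $O=\{t:j\in N_t,\ R_{jt}\text{ occurs}\}$. Resource $j$ accepts exactly the requests of $O$ that find it free, so Corollary~\ref{cor:single} applies.
\end{proof}

\begin{remark}\label{rk:nonmono}
Adding a resource can hurt a request. Let $i$ precede $j$, with deterministic durations $\infty$ and $2$. Let requests arrive at times $0,1,2$ with compatible sets $\{i,j\}$, $\{j\}$, $\{i,j\}$. The last request is served if $i$ is deleted, and lost if $i$ is present.
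\end{remark}

\subsection{Reduction to a Single Edge.}
Fix a request $t$ and a resource $i\in N_t$; we call $(i,t)$ an edge. The \emph{reduced system} is obtained by deleting $i$. Let $J$ be the resource that serves $t$ in the reduced system and let $\Pi'$ be its priority, with $\Pi'=0$ if there is none.

For $u\in[0,1]$, let $R(u)$ be the event that $t$ reaches $i$ when $y_i$ is set to $u$. By Lemma~\ref{lem:delete}, $R(u)$ fails exactly when $J$ exists and precedes $i$ at rank $u$. Thus $R(u)$ is determined by the reduced system and decreases in $u$. Define the critical rank
\[
\theta=\theta_{it}=\int_0^1\1_{R(u)}\,du .
\]
Then $R(u)$ holds for $u<\theta$ and fails for $u>\theta$. If $y_i>\theta$, then $J$ also serves $t$ in the full system. Letting $u\downarrow\theta$ shows that
\begin{equation}\label{eq:crit}
\Pi'\ge r_ih(\theta)\qquad\text{on }\{\theta<1\}.
\end{equation}

We divide each reward into three shares. Let $\gamma$ be measurable with $0\le\gamma\le h$ and $f:=1-h-\gamma\ge0$. Set
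\[
F(y)=\int_0^yf(u)\,du,\qquad V_t=\Pi_t+\sum_jz_{jt}r_j\gamma(y_j)\1_{R_{jt}},
\]
and, for the edge $(i,t)$,
\begin{equation}\label{eq:beta}
\beta=\sum_{j\ne i}\frac{r_j}{r_i}\,\E\big[(1-\theta)\1_{\{J=j\}}\big]\,\E\big[\gamma(y_j)\theta\big].
\end{equation}

\begin{proposition}\label{prop:edge}
Let Assumption~\ref{asm} hold.
\begin{enumerate}[label=(\roman*)]
\item If $\E V_t+r_i\E F(\theta_{it})\ge\Gamma r_i$ for every edge, then $\ALG\ge\Gamma\,\LP$.
\item For every edge, $\E V_t\ge r_i\E[(1-\theta)h(\theta)]+r_i\beta$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Part (i).} Since $h+f+\gamma=1$,
\[
\ALG=\sum_t\E\Pi_t+\sum_ir_i\E[f(y_i)M_i]+\sum_jr_j\E[\gamma(y_j)M_j].
\]
Apply Proposition~\ref{prop:through} to the second sum with $x=(x^*_{it})_t$. Apply it to the third with $x=(z_{jt})_t$, which is feasible by Lemma~\ref{lem:feasible}. The rank $y_i$ is independent of the reduced system, so $\E[f(y_i)\1_{R_{it}}]=\E F(\theta_{it})$. Hence
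\[
\ALG\ge\sum_t\E V_t+\sum_{i,t}x^*_{it}r_i\E F(\theta_{it})\ge\sum_{i,t}x^*_{it}\big(\E V_t+r_i\E F(\theta_{it})\big),
\]
where we used $V_t\ge0$ and $\sum_ix^*_{it}\le1$.

\smallskip\noindent
\emph{Part (ii).} If $t$ does not reach $j$, then $\Pi_t\ge\pi_j\ge r_j\gamma(y_j)$. Since $\sum_jz_{jt}\le1$, it follows that
\begin{equation}\label{eq:V}
V_t\ge\sum_jz_{jt}r_j\gamma(y_j)
\end{equation}
on every sample path. Use \eqref{eq:V} on $\{y_i\le\theta\}$, and use $V_t\ge\Pi_t=\Pi'$ on $\{y_i>\theta\}$. Integrating over $y_i$ and applying \eqref{eq:crit}, we get
\[
\E V_t\ge r_i\E[(1-\theta)h(\theta)]+\sum_{j\ne i}z_{jt}r_j\E[\gamma(y_j)\theta].
\]
Finally, $z_{jt}\ge\PP(J=j,\ y_i>\theta)=\E[(1-\theta)\1_{\{J=j\}}]$.
\end{proof}

By Proposition~\ref{prop:edge}, it suffices to bound $\E\Phi(\theta)+\beta$ from below, where
\[
\Phi(y)=(1-y)h(y)+F(y).
\]
When $\gamma=0$ we have $\int_0^1\Phi=1/2$ for every $h$, so any improvement must come from $\beta$. We choose $h$ so that $\Phi$ exceeds $1/2$ at both ends of $[0,1]$, and let $\beta$ pay for the deficit in between. For $\tau\in(0,1/12]$ put
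\[
\ep=\frac{\tau}{36+9\tau},\qquad b=\frac13-3\ep,\qquad \sigma(y)=\max\{1-y,\tau\},
\]
so that $b\tau=12\ep$. Define
\begin{equation}\label{eq:h}
h(y)=\frac12-3\ep+4\ep\sigma(y)-\frac{\tau^2}{6\sigma(y)^2},\qquad \gamma(y)=b\,\1_{\{y>1-\tau\}} .
\end{equation}

\begin{lemma}\label{lem:Phi}
The functions \eqref{eq:h} meet the requirements above, $h$ is constant on $[1-\tau,1]$, and
\[
\Phi(y)\ge\frac12-\frac{\tau^2}6+\ep-6\ep\,y(1-y),\qquad y\in[0,1].
\]
\end{lemma}
\begin{proof}
The function $h$ is continuous and nonincreasing, with $h(0)=\frac12+\ep-\frac{\tau^2}{6}$ and $h(1)=b+4\ep\tau$. Thus $\gamma\le h$ and $h+\gamma<1$. The asserted bound is an equality at $y=0$, and $\Phi'=(1-y)h'+1-2h-\gamma$. For $y<1-\tau$, with $\sigma=1-y$,
\[
\Phi'(y)=\Big(-4\ep\sigma-\frac{\tau^2}{3\sigma^2}\Big)+\Big(6\ep-8\ep\sigma+\frac{\tau^2}{3\sigma^2}\Big)=6\ep(2y-1).
\]
For $y>1-\tau$ we have $\Phi'(y)=1-3b-8\ep\tau=(9-8\tau)\ep\ge6\ep(2y-1)$. Integration completes the proof.
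\end{proof}

\subsection{The Influence of a Single Rank.}
The difficulty in \eqref{eq:beta} is that $\theta$ may be small precisely when $y_j>1-\tau$. Lemma~\ref{lem:delete} limits this dependence.

For $j\ne i$, let $L_j(u)$ be the event that $j$ does not precede $i$ at rank $u$. It depends only on $y_j$. Let $R_j(u)$ be defined like $R(u)$, but with $j$ deleted. It is independent of $y_j$. On $L_j(u)$, every resource that precedes $i$ at rank $u$ also precedes $j$. Lemma~\ref{lem:delete} therefore gives
\begin{equation}\label{eq:stop}
R(u)\cap L_j(u)=R_j(u)\cap L_j(u).
\end{equation}

\begin{proposition}\label{prop:equal}
Suppose all rewards are equal. With the choice \eqref{eq:h}, $\beta\ge6\ep\,\E[\theta(1-\theta)]$.
\end{proposition}
\begin{proof}
Put $\theta_j=\int_0^1\1_{R_j(u)}du$, which is independent of $y_j$. Here $L_j(u)=\{y_j\ge u\}$, so \eqref{eq:stop} yields $\min\{\theta,y_j\}=\min\{\theta_j,y_j\}$. In particular $\theta=\theta_j$ when $y_j>\theta_j$. Bounding $\theta$ by $1$ otherwise,
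\[
\E\theta\le\E[(1-\theta_j)\theta_j+\theta_j]\le2\,\E\min\{\theta_j,\tfrac12\}.
\]
On $\{y_j>1-\tau\}$ we have $\theta\ge\min\{\theta_j,\frac12\}$. Hence $\E[\gamma(y_j)\theta]\ge\frac12b\tau\,\E\theta=6\ep\,\E\theta$. Since $J$ exists whenever $\theta<1$, \eqref{eq:beta} and Jensen's inequality give
\[
\beta\ge6\ep\,\E\theta\,(1-\E\theta)\ge6\ep\,\E[\theta(1-\theta)].\qedhere
\]
\end{proof}

With unequal rewards $L_j(u)$ can be a rare event, and this argument no longer applies to each $j$. We use instead the fact that one event cannot be strongly correlated with many independent ones.

\begin{lemma}\label{lem:infl}
Fix $0<u<v<1$. Let
\[
m=\PP(u<\theta<v),\qquad m_j=\PP(u<\theta<v,\ J=j),\qquad q_j=\PP(R_j(u)).
\]
Then $\sum_{j\ne i}m_jq_j\ge\frac34m^3$.
\end{lemma}
\begin{proof}
We may assume $m>0$, and we sum only over those $j$ with $m_j>0$. Write $A=\{u<\theta<v\}$, $X=\sum_jm_jq_j$ and $p_j=\PP(L_j(u))$. By \eqref{eq:stop}, $\PP(R(u)\cap L_j(u))=p_jq_j$. This event contains $A\cap\{J=j\}$, so $m_j\le p_jq_j$. Consider
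\[
Y=\sum_j\frac{m_j}{p_j}\1_{L_j(u)} .
\]
Its summands are independent, and $A\subseteq R(u)$. Therefore
\[
\E Y=m,\qquad \operatorname{Var}Y\le\sum_j\frac{m_j^2}{p_j}\le X,\qquad \E[Y\1_A]\le\E[Y\1_{R(u)}]=X .
\]
By the Cauchy--Schwarz inequality,
\[
m^2-X\le-\operatorname{Cov}(Y,\1_A)\le\sqrt{m(1-m)X}.
\]
If $X<\frac34m^3$, division by $m^2$ gives $1<\frac34m+\sqrt{\frac34(1-m)}$. This is impossible, because $\sqrt a\le a+\frac14$ for all $a\ge0$.
\end{proof}

\begin{proposition}\label{prop:weighted}
Let the rewards be arbitrary. With the choice \eqref{eq:h} and $\tau=1/50$,
\[
\beta\ge6\ep\,\E[\theta(1-\theta)]-0.6972\,\ep .
\]
\end{proposition}
\begin{proof}
In \eqref{eq:beta}, write $1-\theta=\int_0^1\1_{\{\theta<v\}}dv$ in the first expectation and $\theta=\int_0^1\1_{R(u)}du$ in the second. In the notation of Lemma~\ref{lem:infl}, with all double integrals taken over $0<u<v<1$,
\begin{equation}\label{eq:double}
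\beta\ge\iint\sum_{j\ne i}\frac{r_j}{r_i}\,m_j\,\E\big[\gamma(y_j)\1_{R(u)}\big]\,du\,dv .
\end{equation}
Suppose that $u<1-\tau$ and $m_j>0$. With positive probability, $j$ precedes $i$ at rank $v$ but not at rank $u$. Hence
\[
r_jh(0)\ge r_ih(v)\qquad\text{and}\qquad r_jh(1)\le r_ih(u).
\]
Recall that $h$ is constant on $[1-\tau,1]$ and that ties favor the smaller rank. The second inequality thus shows that $\{y_j>1-\tau\}\subseteq L_j(u)$. By \eqref{eq:stop},
\[
\E[\gamma(y_j)\1_{R(u)}]=b\tau q_j=12\ep q_j .
\]
Set $\kappa=\1_{\{u<1-\tau\}}h(v)/h(0)\in[0,1]$. Then \eqref{eq:double} and Lemma~\ref{lem:infl} give
\begin{equation}\label{eq:cube}
\beta\ge12\ep\iint\tfrac34\kappa\,m^3\,du\,dv .
\end{equation}

Let $d=v-u$. The maximum of $dm-\frac34m^3$ over $m\ge0$ is $\frac49d^{3/2}$. As $m\le1$, this implies
\[
\tfrac34\kappa m^3\ge dm-\tfrac49d^{3/2}-(1-\kappa)d .
\]
We integrate the three terms. By Fubini's theorem $\iint (v-u)\,m\,du\,dv=\frac12\E[\theta(1-\theta)]$, and a direct computation gives $\iint\frac49d^{3/2}\,du\,dv=\frac{16}{315}$. For the last term, note that $\ep=1/1809$, so that $h(0)\ge\frac12$. Moreover
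\[
h(0)-h(v)\le4\ep v+\frac{\tau^2}{6\sigma(v)^2},\qquad \int_0^1\frac{dv}{\sigma(v)^2}\le\frac2\tau .
\]
Since $1-\kappa\le\1_{\{u\ge1-\tau\}}+2(h(0)-h(v))$, we obtain
\[
\iint(1-\kappa)(v-u)\,du\,dv\le\frac{\tau^3}6+\int_0^1\big(h(0)-h(v)\big)v^2\,dv\le\frac{\tau^3}6+\ep+\frac\tau3 .
\]
Finally $\frac{16}{315}+\frac{\tau^3}6+\ep+\frac\tau3<0.0581$ and $12\cdot0.0581=0.6972$. Substituting in \eqref{eq:cube} proves the claim.
\end{proof}

\subsection{The Competitive Ratios.}
We can now answer the first question of the introduction.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{asm} hold, with arbitrary capacities and usage distributions, and treat each unit as a separate resource.
\begin{enumerate}[label=(\roman*)]
\item If all rewards are equal, Ranking satisfies $\ALG\ge0.501\,\LP\ge0.501\,\OPT$.
\item For arbitrary rewards, perturbed greedy with $h$ given by \eqref{eq:h} and $\tau=1/50$ satisfies $\ALG\ge0.5001\,\LP\ge0.5001\,\OPT$.
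\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:edge} we need only bound $\E\Phi(\theta)+\beta$ for each edge.

\smallskip\noindent
\emph{Part (i).} The algorithm does not depend on $h$, so we may analyze it with $\tau=1/12$ and $\ep=1/441$. Lemma~\ref{lem:Phi} and Proposition~\ref{prop:equal} give
\[
\E\Phi(\theta)+\beta\ge\frac12-\frac1{864}+\frac1{441}>0.501 .
\]

\noindent
\emph{Part (ii).} Lemma~\ref{lem:Phi} and Proposition~\ref{prop:weighted} give
\[
\E\Phi(\theta)+\beta\ge\frac12-\frac1{15000}+\frac{0.3028}{1809}>0.5001 .\qedhere
\]
\end{proof}

For a broad class of distributions, the effect in Remark~\ref{rk:nonmono} can be removed by a coupling. We say that $G$ has \emph{decreasing failure rate} if, for every $u\ge0$, the ratio $\bar G(a+u)/\bar G(a)$ is nondecreasing on $\{a\ge0:\bar G(a)>0\}$. Examples are exponential laws, their mixtures, and all laws on $\{0,\infty\}$.

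\begin{theorem}\label{thm:dfr}
Let Assumption~\ref{asm} hold, and suppose every $G_i$ has decreasing failure rate. Then perturbed greedy with $h(y)=1-e^{y-1}$ satisfies $\ALG\ge(1-1/e)\LP$. No online algorithm has a larger competitive ratio on this class.
\end{theorem}
\begin{proof}
Fix an edge $(i,t)$. We first show that $\E\Pi_t\ge\E\Pi'$. Run the full and the reduced systems with common ranks and common independent uniform variables $U_{j,n}$. If $j$ is held by request $s$ just after the decision on request $n$, let it remain in use at request $n+1$ exactly when
\[
U_{j,n}\le K_j(s,n+1)/K_j(s,n).
\]
Each system has the correct law. By hypothesis, the ratio on the right is nonincreasing in $s$.

We claim that every $j\ne i$ in use in the full system is also in use in the reduced one, by a request that arrived no later. Returns preserve this property, by the monotonicity of the ratio. Now suppose that the full system assigns a request to $j\ne i$. If $j$ is in use in the reduced system, the property persists. If $j$ is free there, then it is the first free compatible resource there too, because every resource free in the reduced system is free in the full one. Both systems then choose $j$. This proves the claim, and hence $\Pi_t\ge\Pi'$ under the coupling.

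We conclude as in \cite{DJK}. Take $\gamma=0$, so that $V_t=\Pi_t$. Since $h(1)=0$, the inequality in \eqref{eq:crit} also holds on $\{\theta=1\}$. Therefore
\[
\E V_t+r_i\E F(\theta)\ge r_i\E[h(\theta)+F(\theta)]=(1-1/e)r_i,
\]
and Proposition~\ref{prop:edge}(i) applies. The class contains resources that never return, so the upper bound is that of \cite{KVV}.
\end{proof}

\section{Competitive Ratio for Large Capacities}\label{sec:large}

\subsection{Setup.}
We now keep the units of each resource together, and number those of resource $i$ by $1,\dots,c_i$.

\begin{definition}[Rank-based allocation \cite{GIU}]\label{def:rba}
Let $k_{it}$ be the largest number of a free unit of $i$ when request $t$ arrives, with $k_{it}=0$ if none is free. Among the resources $i\in N_t$ with $k_{it}>0$, choose one that maximizes $r_i(1-e^{-k_{it}/c_i})$, and assign its unit $k_{it}$.
\end{definition}

Under this rule the requests sent to a unit depend on its own past durations, and Corollary~\ref{cor:single} is not available. For a block of many units it holds approximately.

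\subsection{Throughput of a Block of Units.}
\begin{proposition}\label{prop:block}
Consider any policy and a fixed block of $m$ units of resource $i$. Let $W$ be the total number of matches of the block, and let $B_t$ be the number of its units in use when request $t$ arrives. For every deterministic $x$ feasible for $i$ and every $\eta\in(0,1)$,
\[
\sum_tx_t\,\PP(B_t=m)\le\frac{c_i}{(1-\eta)m}\,\E W+e^{-\eta^2m/2}\sum_tx_t .
\]
\end{proposition}
\begin{proof}
Let $w_s$ be the indicator that request $s$ is matched to the block. Then
\[
B_t=\sum_{s<t}w_s\1_{\{S_{i,s}>a_t-a_s\}},\qquad\text{and we set}\qquad\rho_t=\sum_{s<t}w_sK_i(s,t).
\]

\noindent
\emph{Times at which $\rho_t$ is large.} Put
\[
\tilde x_t=\frac{(1-\eta)m}{c_i}\,x_t\,\1_{\{\rho_t>(1-\eta)m\}} .
\]
Whenever $\tilde x_t>0$, we have $(K_i\tilde x)_t\le(1-\eta)m<\rho_t\le(K_iw)_t$. Lemma~\ref{lem:comp} therefore gives $\sum_t\tilde x_t\le W$ on every sample path, and so
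\begin{equation}\label{eq:large}
\sum_tx_t\,\PP\big(\rho_t>(1-\eta)m\big)\le\frac{c_i}{(1-\eta)m}\,\E W .
\end{equation}

\noindent
\emph{Times at which $\rho_t$ is small.} Freeze $t$ and let $\lambda>0$. The variable $w_s$ is determined before $S_{i,s}$ is drawn, and $1+(e^\lambda-1)p\le\exp((e^\lambda-1)p)$. Hence
\[
n\longmapsto\exp\sum_{s\le n}w_s\Big(\lambda\1_{\{S_{i,s}>a_t-a_s\}}-(e^\lambda-1)K_i(s,t)\Big),\qquad 0\le n<t,
\]
is a supermartingale for the filtration generated by the policy's randomness and the $S_{j,s}$ with $s\le n$. It follows that $\E\exp(\lambda B_t-(e^\lambda-1)\rho_t)\le1$. Taking $e^\lambda=1/(1-\eta)$ and applying Markov's inequality,
\begin{equation}\label{eq:small}
\PP\big(B_t=m,\ \rho_t\le(1-\eta)m\big)\le e^{m(\log(1-\eta)+\eta)}\le e^{-\eta^2m/2}.
\end{equation}
Multiply \eqref{eq:small} by $x_t$, sum over $t$, and add \eqref{eq:large}.
\end{proof}

The exceptional probabilities are summed against the deterministic schedule $x$. No union bound over time is taken, and the estimate is uniform in $T$ and $G_i$.

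\begin{theorem}\label{thm:rba}
Let Assumption~\ref{asm} hold, with arbitrary usage distributions and $c_{\min}:=\min_ic_i\ge3$. Then rank-based allocation satisfies
\[
\ALG\ge\Big(1-\frac1e-6\Big(\frac{\log c_{\min}}{c_{\min}}\Big)^{1/3}\Big)\LP .
\]
\end{theorem}
\begin{proof}
Let $n_{il}$ be the number of matches of unit $l$ of resource $i$. Define
\[
X_i=\sum_tx^*_{it},\qquad P_i=\sum_{l=1}^{c_i}e^{-l/c_i}\,\E n_{il},\qquad \Delta_i=\sum_tx^*_{it}\,\E\big[e^{-k_{it}/c_i}-e^{-1}\big]\in[0,X_i].
\]
Split the reward of each match of that unit into $r_i(1-e^{-l/c_i})$ and $r_ie^{-l/c_i}$. At request $t$ the first part equals $\max_{i\in N_t}r_i(1-e^{-k_{it}/c_i})$, and this maximum is $0$ if $t$ is lost. Since $\sum_ix^*_{it}\le1$,
\begin{equation}\label{eq:rba}
\ALG\ge\sum_ir_i\big((1-1/e)X_i-\Delta_i+P_i\big).
\end{equation}

Fix $i$. Write $c=c_i$, $\eta=(\log c/c)^{1/3}<1$ and $m=\lceil\eta c\rceil\le c$. We have
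\[
e^{-k_{it}/c}-e^{-1}=\sum_{k=1}^c\delta_k\1_{\{k_{it}<k\}},\qquad \delta_k=e^{-(k-1)/c}-e^{-k/c}\le\frac{e^{-(k-1)/c}}{c}.
\]
The terms with $k>c-m+1$ contribute at most $(m/c)X_i$ to $\Delta_i$. For every other $k$, the event $\{k_{it}<k\}$ implies that units $k,\dots,k+m-1$ are all in use. Apply Proposition~\ref{prop:block} to these blocks. As $\sum_k\delta_k\le1$,
\[
\Delta_i\le\frac1{(1-\eta)m}\sum_{k=1}^{c-m+1}e^{-(k-1)/c}\sum_{l=k}^{k+m-1}\E n_{il}+\Big(\frac mc+e^{-\eta^2m/2}\Big)X_i .
\]
Each $l$ lies in at most $m$ blocks, and for those blocks $e^{-(k-1)/c}\le e^{m/c}e^{-l/c}$. The first term on the right is thus at most $e^{m/c}P_i/(1-\eta)$. Multiplying by $(1-\eta)e^{-m/c}$, which lies between $1-\eta-m/c$ and $1$, we find
\[
P_i-\Delta_i\ge-\Big(\eta+\frac{2m}c+e^{-\eta^2m/2}\Big)X_i\ge-6\eta X_i .
\]
The last step uses $m/c\le\eta+1/c\le2\eta$ and $e^{-\eta^2m/2}\le c^{-1/2}\le\eta$. Since $\log c/c$ decreases for $c\ge3$, substitution in \eqref{eq:rba} proves the theorem.
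\end{proof}

\begin{remark}
The constant $1-1/e$ cannot be improved, even by randomized algorithms and for resources that never return \cite{MSVV}. The distribution-dependent algorithm of \cite{GIU} approaches it faster, with an error of order $\sqrt{\log c_{\min}/c_{\min}}$.
\end{remark}

\section{Operational Perspectives}\label{sec:oper}

\subsection{Information Requirements.}
To run the algorithms of Definitions~\ref{def:pg} and~\ref{def:rba}, an operator needs only the rewards, the capacities and the set of free units. The fluid program and the mean schedule $z$ appear only in the analysis. In particular, Theorem~\ref{thm:rba} shows that estimating usage distributions cannot improve the limiting competitive ratio of large systems.

\subsection{Time-Varying Durations.}
The proofs of Theorems~\ref{thm:main} and~\ref{thm:rba} use two facts about the durations: they are independent, and $\PP(S_{i,s}>a_t-a_s)$ is nondecreasing in $s<t$. Both theorems therefore remain valid when the law of $S_{i,s}$ changes with $s$, provided that the return time $a_s+S_{i,s}$ is stochastically nondecreasing in $s$. This covers returns that are processed only during opening hours, and independent, identically distributed workloads served at a deterministic time-varying speed.

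\section{Conclusion}\label{sec:concl}
We have shown that the greedy ratio $1/2$ is not optimal for online matching with stochastically reusable resources, and that a deterministic rule which ignores the usage distributions is asymptotically optimal for large capacities. Both results rest on one comparison principle for the Volterra equation of a loss system.

The constants in Theorem~\ref{thm:main} are small, and we do not expect them to be sharp. For unit capacities and general distributions, the optimal ratio is now known to lie between $0.5001$ and $1-1/e$. Its exact value remains open, as do the exact ratio of Ranking and the best error rate for rank-based allocation.

\end{document}
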